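\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\cc}{\mathbf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\seg}[1]{\langle #1\rangle}

\begin{document}
\title{Aspherical 3-manifolds have a uniform $k$-plane property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that there is a single integer $k$ such that every closed orientable aspherical 3-manifold contains an immersed $\pi_1$-injective surface with the $k$-plane property. The Haken manifolds are those for which $k=2$ is enough. It follows that the fundamental group of a closed orientable 3-manifold, if infinite, acts without a fixed point on a CAT(0) cube complex of dimension less than $k$. For hyperbolic manifolds the action is cocompact with cyclic stabilisers. No assumption is made on volume or injectivity radius.
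\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is how far an aspherical 3-manifold can be from being Haken. Several combinatorial structures have been proposed as replacements for an embedded incompressible surface. One is the disk-condition of J. Coffey and H. Rubinstein \cite{CR}, in which the manifold is a union of three injective handlebodies and the dual 2-complex is non-positively curved. Others are the non-positively curved cubings of I. Aitchison and H. Rubinstein \cite{AR}, and the surfaces with the 4-plane property of J. Hass and P. Scott \cite{HS}. Each has a complexity that is fixed in advance, and each occurs in some non-Haken manifolds. However, Sol manifolds fail the disk-condition, as the handlebodies would be solid tori and the manifold would be Seifert fibered. Also T. Li \cite{Li} found infinitely many hyperbolic manifolds with no non-positively curved cubing. We show that there is a structure of this kind that is present in every closed orientable aspherical 3-manifold.

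A finite collection of immersed closed $\pi_1$-injective surfaces has the \textbf{$k$-plane property} if their lifts to the universal cover are embedded planes, and any $k$ distinct planes include a disjoint pair. Our main theorem is:

\begin{theorem}\label{thm:main}
There is an integer $k$ such that every closed orientable aspherical 3-manifold contains an immersed closed orientable $\pi_1$-injective surface with the $k$-plane property.
\end{theorem}

Nearly all the work is in the hyperbolic case, where more is true. Fix a number $\mu_0>0$ less than the Margulis constant, and use it to define the thick and thin parts.

\begin{theorem}\label{thm:hyp}
There is an integer $k$ such that every complete orientable hyperbolic 3-manifold of finite volume contains a finite collection of immersed closed quasi-Fuchsian surfaces with the following properties. The collection has the $k$-plane property, and each geodesic of $\HH^3$ that meets the thick part has its two ends separated by one of the planes.
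\end{theorem}

The construction of M. Sageev \cite{Sa1} then gives:

\begin{corollary}\label{cor:cube}
There is an integer $k$ such that, if $M$ is a closed orientable 3-manifold and $\pi_1(M)$ is infinite, then $\pi_1(M)$ acts without a global fixed point on a CAT(0) cube complex of dimension less than $k$. If $M$ is hyperbolic, the action can be chosen to be cocompact, with each non-trivial point stabiliser conjugate into the cyclic group of a closed geodesic of length at most $\mu_0$.
\end{corollary}

These statements are known if $k$ is allowed to depend on the manifold. J. Kahn and V. Markovic \cite{KM1} constructed quasi-Fuchsian surfaces in all closed hyperbolic 3-manifolds, and J. Kahn and A. Wright \cite{KW} extended their method to manifolds with cusps. Each such surface in a closed manifold has the $k$-plane property for some $k$ \cite{GMRS,RS}. N. Bergeron and D. Wise \cite{BW} used these surfaces to build the cube complexes in I. Agol's proof of the virtual Haken conjecture \cite{Ag}. The constants in \cite{KM1,KW} depend on the manifold, in particular on the rate of mixing of its frame flow. What is new here is that $k$ does not depend on the manifold. There is no such bound for cubulated hyperbolic groups in general, by work of Z. Munro \cite{Mu}.

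In section \ref{sec:defs} the problem is reduced to linear algebra. Given a family of closed, nearly geodesic, framed curves, called cuffs, it is enough to write their sum as the boundary of a non-negative combination of nearly flat right-angled hexagons, with bounded denominators. In section \ref{sec:condition} we give a condition under which an approximate solution can be corrected to an exact one. The correction is local, which is why volume plays no part. In section \ref{sec:construction} we construct cuffs and an approximate solution that stay within a bounded distance of the thick part. The theorems are proved in section \ref{sec:planes}.

We use neither mixing nor the known surface subgroup theorems, but several ideas come from earlier work. The use of Hall's marriage theorem with doubling is from \cite{KM1}. Correcting a nearly balanced measure by a homological argument is from \cite{KM2}, and discarding the few pieces that go far into a cusp is from \cite{KW}. L. Bowen \cite{Bo} used small cells and Haar measure to perturb free groups into lattices. D. Calegari and A. Walker \cite{CW} built surfaces in free groups whose boundary is a prescribed equidistributed family of curves.

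\section{Definitions and preliminaries}\label{sec:defs}

Until section \ref{sec:seifert}, $M=\Gamma\backslash\HH^3$ is a complete orientable hyperbolic 3-manifold of finite volume. No constant will depend on $M$, and `bounded' means bounded independently of $M$.

Identify $G=\mathrm{PSL}_2(\mathbb C)$ with the oriented frame bundle of $\HH^3$, so that the frame $g$ is based at $go$. Let $K\cong \mathrm{SO}(3)$ be the stabiliser of $o$. Let $d$ be a left-invariant and right $K$-invariant Riemannian distance on $G$ for which $g\mapsto go$ is 1-Lipschitz. Let $m$ be Haar measure, which is bi-invariant.

\subsection{The hexagon tiling}

Tile a plane $\HH^2\subset\HH^3$ by regular right-angled hexagons, with a vertex at $o$. The side length is $\cosh^{-1}2=1.31\ldots$. Colour the edges so that \textbf{cuff edges} and \textbf{seams} alternate around each hexagon. The cuff edges form disjoint lines, the \textbf{cuffs}, which cut $\HH^2$ into \textbf{regions}. A \textbf{corner} is a hexagon together with one of its vertices.

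Each isometry of $\HH^2$ extends to a unique element of $G$, with reflections extending to half-turns. Let $\Lambda<G$ be the symmetry group of the coloured tiling. It acts simply transitively on corners. We fix a corner at $o$ and so identify the corners with $\Lambda$. Let $r$ and $j$ be the reflections in the cuff and the seam of this corner. Let $a$ be the translation along its cuff edge by one side length, and $b$ the rotation of $\HH^2$ by $\pi$ about the midpoint of its seam. Then $r,j\in K$, and $\Lambda$ is the Coxeter group on $r,j,aj,bj$. Its relations are
\[
b^2=j^2=r^2=(aj)^2=(bj)^2=(jr)^2=(ab)^3=1,\qquad ar=ra .
\]
The corners $\lambda,\lambda ab,\lambda abab$ are alternate corners of one hexagon. The corners $\lambda,\lambda b$ are at opposite ends, and on opposite sides, of a seam. The corners along a cuff form a coset of
\[
A=\langle a,j,r\rangle=(\langle aj\rangle*\langle j\rangle)\times\langle r\rangle .
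\]

\begin{defn}
A pair of frames $(g,g')$ is an \textbf{$\eps$-seam} if $d(gb,g')<\eps$ and $d(g,g'b)<\eps$.
\end{defn}

\begin{lemma}\label{lem:qi}
There are $\eps_0>0$ and $\kappa$ with the following property. Suppose $F:\Lambda\to G$ satisfies $d(F(\lambda s),F(\lambda)s)\le2\eps_0$ for all $\lambda$ and all $s\in\{a,b,j,r\}$. Then $\lambda\mapsto F(\lambda)o$ is a $(\kappa,\kappa)$-quasi-isometric embedding, and its limit set is a quasicircle. If $d(g,F(1))\le\eps_0$, this quasicircle separates the ends of the geodesic normal to $g\HH^2$ at $go$.
\end{lemma}

\begin{proof}
As $\eps_0\to0$, the maps $\lambda'\mapsto F(\lambda)^{-1}F(\lambda\lambda')$ converge to the inclusion on each finite set, uniformly in $F$ and $\lambda$. So geodesics of $\Lambda$ are sent to paths that are quasi-geodesic, with fixed constants, on as large a scale as we wish. The local-to-global principle \cite[Chapter 3]{CDP} gives $\kappa$. The boundary map is then quasisymmetric, so its image is a quasicircle. By stability of quasi-geodesics, the boundary map of $g^{-1}F$ converges uniformly to the inclusion of $\partial\HH^2$ as $\eps_0\to0$. This gives the last statement.
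\end{proof}

Fix such an $\eps_0$, which we may take to be small.

\subsection{Bent planes}

We need a random perturbation of the tiling which keeps each cuff rigid but lets the three cuffs of a hexagon move in all directions.

\begin{lemma}\label{lem:bent}
For each $\eps>0$ there is a measure $\PP$ on maps $F:\Lambda\to G$ such that:
\begin{enumerate}
\item $F(\lambda\alpha)=F(\lambda)\alpha$ for $\alpha\in A$, and each $(F(\lambda),F(\lambda b))$ is an $\eps$-seam.
\item $\PP$ is the product of $m$, for $F(1)$, and a probability measure, for $F(1)^{-1}F$. It is invariant under $F\mapsto F(\lambda\,\cdot)$ for each $\lambda\in\Lambda$.
\item The triple $(F(1),F(ab),F(abab))$ has a continuous density $w$ with respect to $m^3$, and $w(1,ab,abab)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
An $A$-equivariant map $F$ is determined by $F(1)$ and the function $\zeta(\lambda)=F(\lambda)^{-1}F(\lambda b)$. By the presentation of $\Lambda$, the only conditions on $\zeta$ are
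\[
\zeta(\lambda b)=\zeta(\lambda)^{-1},\quad \zeta(\lambda j)=j\zeta(\lambda)j,\quad
a\zeta(\lambda a)\,a\zeta(\lambda aba)\,a\zeta(\lambda ababa)=1 .
\]
So there is one variable in $G$ for each seam and one equation for each hexagon. Different regions do not interact.

Let $Y$ be the six-holed sphere made by gluing eight hexagons along their seams, in the pattern of the faces of an octahedron. Each region is a universal cover of $Y$. The symmetry group of $Y$ is transitive on corners, so the covering map is unique up to a symmetry. Let $\mathcal Z\subset G^{12}$ be the set of solutions on a region that are lifted from $Y$.

Cut $Y$ along two seams of one hexagon. The result $Y'$ is connected and its fundamental group has rank 3. At the solution $\zeta\equiv b$, the derivative of the eight equations is the coboundary map from seams to hexagons, with twisted coefficients in the Lie algebra $\mathfrak g$. Restrict it to the ten seams that were not cut. An element of the dual of its cokernel is an equivariant $\mathfrak g^*$-valued function on hexagons whose values agree across these seams. So it is a vector fixed by the non-elementary Fuchsian group $\pi_1(Y')$, and is zero. Thus $\mathcal Z$ is a manifold near $\zeta\equiv b$, and its projection to the variables of the two cut seams is a submersion there.

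Choose a smooth probability density on $\mathcal Z$ that is invariant under the symmetries of $Y$, positive at $\zeta\equiv b$, and has small compact support. Use it independently in each region, and give $F(1)$ the measure $m$. Then (1) is clear, and (2) follows from right-invariance of $m$. The triple in (3) is $(g,ga\zeta_1,ga\zeta_1a\zeta_2)$, where $\zeta_1,\zeta_2$ belong to two seams of a hexagon. So (3) follows from the submersion.
\end{proof}

We call these maps \textbf{bent planes}. The function $w$ is left-invariant, cyclically symmetric and compactly supported modulo $G$. The pair $(F(1),F(b))$ has a density $v$, and by (2)
\begin{equation}\label{eq:v}
v(g,g')=\int w(ga^{-1},g',g'')\,dg''=v(g',g),\qquad \int v(g,g')\,dg'=1 .
\end{equation}

\subsection{Cuff systems and fillings}

\begin{defn}
A \textbf{$\delta$-system} is a set $\Omega$ with a free left action of $\Gamma$ having finitely many orbits, a commuting right action of $A$, and a $\Gamma$-equivariant map $x:\Omega\to G$, such that $d(x(\om s),x(\om)s)\le\delta$ for $s\in\{a,j,r\}$.
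\end{defn}

We think of $\om$ as lying at $x(\om)$, although $x$ need not be injective. A triple $(\om_1,\om_2,\om_3)$ is an \textbf{$\eps$-hexagon} if each $(\om_ia,\om_{i+1})$ is an $\eps$-seam, with indices mod 3. We always take $\delta\le\eps_0$ so small that $(\om j,\om'j)$ is a $2\eps_0$-seam whenever $(\om,\om')$ is an $\eps_0$-seam.

Form a 2-complex $Z$ with vertex set $\Omega$. It has an edge $\seg\om$ from $\om$ to $\om a$, and a \textbf{seam} $[\om,\om']=-[\om',\om]$ from $\om$ to $\om'$ for each pair of distinct elements. It has a face for each cyclically ordered triple of elements for which the following formula makes sense:
\[
\partial(\om_1,\om_2,\om_3)=\sum_{i=1}^3\bigl(\seg{\om_i}+[\om_ia,\om_{i+1}]\bigr).
\]
As $\Gamma$ is torsion-free, it acts freely on $Z$. A \textbf{chain} will be a $\Gamma$-invariant rational chain supported on finitely many orbits. Let $\cc$ be the 1-cycle $\sum_\om\seg\om$.

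\begin{defn}
A \textbf{filling} of $\Omega$ is a 2-chain $W\ge0$, supported on $\eps_0$-hexagons, with $\partial W=\cc$.
\end{defn}

\begin{lemma}\label{lem:glue}
Let $W$ be a filling and $D$ a positive integer with $DW$ integral. Then there is a closed orientable hyperbolic surface $\Sigma$ tiled by the coloured hexagons, and a cover $\hat\Sigma\to\Sigma$ with group $\Gamma$, neither necessarily connected, with the following property. The corners of $\hat\Sigma$ are labelled by $\Omega$, equivariantly for $\Gamma$ and $A$. The labels of corners $\lambda$ and $\lambda b$ form a $2\eps_0$-seam. Each element of $\Omega$ labels exactly $32D\cdot D!$ corners.
\end{lemma}

\begin{proof}
Take $DW(h)$ oriented hexagons for each face $h$ of $\Gamma\backslash Z$. Each seam has coefficient zero in $\partial W$, so the seams of these hexagons can be glued in pairs. This gives a compact oriented surface $\Sigma_0$ with geodesic boundary, and a map $\Sigma_0\to\Gamma\backslash Z$. The edges $\seg\om$ form disjoint circles in $\Gamma\backslash Z$, and $\partial\Sigma_0$ covers each circle with total degree $D$.

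Put $q=4\cdot D!$. Cap each boundary component of degree $i$ by a disk with a cone point of order $q/i\ge4$. Each component of $\Sigma_0$ becomes a closed orientable hyperbolic 2-orbifold. A. Edmonds, J. Ewing and R. Kulkarni \cite{EEK} proved that such an orbifold has a manifold cover of every degree divisible by twice the least common multiple of its cone orders. Take covers of degree $2q$ and remove the caps. The resulting surface $\Sigma_1$ has $2D$ boundary components over each circle, all of degree $q$.

The involution $r$ permutes the circles. So two copies of $\Sigma_1$ can be glued along their boundaries by a map covering $r$. This gives $\Sigma$. Pull back $Z\to\Gamma\backslash Z$ to each copy. As $r$ commutes with $\Gamma$, the pull-backs glue to give $\hat\Sigma$. In a hexagon over $(\om_1,\om_2,\om_3)$, label the corners at the start and end of the $i$-th cuff edge by $\om_i$ and $\om_iaj$. The two kinds of gluing make the labelling commute with $j$ and $r$. The labels of $\lambda,\lambda b$ are $(\om,\om')$ or $(\om j,\om'j)$ for an $\eps_0$-seam $(\om,\om')$. Each label is used $8qD$ times.
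\end{proof}

\section{A sufficient condition for a filling}\label{sec:condition}

We first show that adding hexagons can replace a badly placed seam by well placed ones. A \textbf{polygon} is a finite union of hexagons in one region that is connected across seams, contains the hexagon with corners $a^{-1},b,bab$, and has the seam of the corners $1,b$ in its boundary. That seam is its \textbf{root}, and its other boundary seams are \textbf{outer}. Here we only use corners in $\langle a,b\rangle$. A \textbf{placement} of a polygon is a choice of $u_c\in G$ for each cuff $c$ that meets it. It sends a corner $\lambda$ on $c$ to $F(\lambda)=u_c\lambda$.

\begin{lemma}\label{lem:push}
There is $\eps_1\in(0,\eps_0/2)$ such that, for every $\eps'>0$, there is a polygon with the following property. Every $\eps_1$-seam is $(F(1),F(b))$ for a placement in which all seams are $\eps_0/2$-seams and the outer seams are $\eps'$-seams.
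\end{lemma}

\begin{proof}
Call $g^{-1}g'b$ the error of the pair $(g,g')$. For small errors, its distance from $1$ is comparable to $\max\{d(gb,g'),d(g,g'b)\}$. List the outer seams of a polygon as $(\lambda_i,\lambda_ib)$, in order from the cuff of $1$ to the cuff of $b$. Their errors $z_i$ can be chosen freely, and the error of the root is $\prod_i\lambda_iz_i\lambda_i^{-1}$. The derivative of this product at the identity is
\[
(X_i)\longmapsto\sum_i\mathrm{Ad}(\lambda_i)X_i .
\]

We claim that, for a large enough polygon, this map has a right inverse of arbitrarily small norm, where the domain has the maximum norm. By duality, using the Killing form, it is enough to show that $\sum_i|\mathrm{Ad}(\lambda_i^{-1})X|$ is uniformly large for unit vectors $X\in\mathfrak g$. The $i$-th term is at least a constant times the length of the Killing field $X$ at $\lambda_io$. As the polygons exhaust one side of the root, we can choose three outer seams converging to three distinct points at infinity. The field $X$ vanishes at no more than two points of the sphere at infinity, and its length tends to infinity near every other point. The claim follows by compactness of the unit sphere of $\mathfrak g$.

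By the implicit function theorem, there are now a polygon and a constant $C$ with the following property. For small $t$, each $t$-seam is the root of a placement whose seams are $Ct$-seams and whose outer seams are $t/2$-seams. Attach a copy of this polygon to each outer seam, and repeat as often as $\eps'$ requires. Any sufficiently small $\eps_1<\eps_0/2C$ will do.
\end{proof}

In the next lemma a $\Gamma$-invariant set of elements of $\Omega$ is given, and its members are called \textbf{regular}. An element $\om$ is \textbf{safe} if $\om\alpha$ is regular for every $\alpha\in A$ of word length at most $\ell$. The \textbf{mass} of a 1-chain at a vertex is the sum of the absolute values of its coefficients on the edges at that vertex.

\begin{lemma}\label{lem:correct}
Given $\eps_2,c>0$, there are an integer $\ell\ge100$ and $\rho,\eta>0$ with the following property. Let $\Omega$ be a $\rho$-system, $N$ a positive integer and $W_0\ge0$ a 2-chain supported on $\eps_1$-hexagons. Put $e=\partial W_0-\cc$, and suppose that:
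\begin{enumerate}
\item Each unit ball of $G$ contains at most $N/c$ elements of $\Omega$.
\item $W_0\ge c/N^2$ on each $\eps_2$-hexagon with regular entries.
\item $e$ has mass at most $\eta$ at each vertex.
\item If $e$ has positive mass at $\om$, then $\om$ is safe, and each ball $U$ of radius $\rho$ centred within $\ell$ of $x(\om)$ contains at least $Nm(U)/2$ safe elements.
\end{enumerate}
Then $\Omega$ has a filling $W$. If $D_0W_0$ is integral, then $DW$ is integral for some $D$ depending only on $\eps_2,c,N,D_0$.
\end{lemma}

\begin{remark}
A small cycle need not bound a small chain. The proof avoids this problem by adding the mirror image of $W_0$. The resulting error can be filled one edge at a time.
\end{remark}

\begin{proof}
Assume that $\eps_2\le\eps_1$. Choose $\eps_3$ much smaller than $\eps_2$, and take the polygon of lemma \ref{lem:push} for $\eps'=\eps_3$. Then choose $\ell$ large, $\rho$ small and $\eta$ small, in this order. In this proof $C$ denotes constants independent of $\eta$ and $N$. All choices are made $\Gamma$-equivariantly.

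Let $\mu_g$ be the uniform probability measure on the safe elements within $\rho$ of $g$. We only use it where (4) applies, so its atoms are at most $C/N$. The symbols for vertices, edges and faces are extended multilinearly to probability measures.

\emph{Step 1. Improving the seams.}
Orient each seam $[\om,\om']$ of $e$ so that its coefficient is negative, say $-t$. Take a placement $F$ with root $(x(\om),x(\om'))$, and send the corners $a^i$ to $\om a^i$ and $ba^i$ to $\om'a^i$. On each other cuff choose a corner $\lambda$ of the polygon, and send $\lambda a^i$ to $\om''a^i$, where $\om''$ is chosen independently according to $\mu_{F(\lambda)}$. Add $t$ times the expected image of the polygon to $W_0$. This cancels $[\om,\om']$, and introduces only outer seams and edges $\seg{\cdot}$.

Doing this for all seams of $e$ gives $W_1\ge W_0$, supported on $3\eps_0/4$-hexagons, with $\partial W_1=\cc+e_1$. All seams of the cycle $e_1$ are $2\eps_3$-seams. Two cuffs share at most one seam, so each outer seam has at least one random end. By (1) and (3), the total mass of $e$ within a bounded distance of any point is at most $C\eta N$. Therefore
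\begin{equation}\label{eq:e1}
\begin{split}
&e_1\text{ has mass at most }C\eta\text{ at each vertex, and}\\
&\text{coefficient at most }C\eta/N\text{ in absolute value on each seam.}
\end{split}
\end{equation}

\emph{Step 2. The mirror image.}
The relation $aja=j$ shows that the following formulas define a chain map $J$:
\begin{gather*}
J\om=\om j,\qquad J\seg\om=-\seg{\om aj},\qquad J[\om,\om']=[\om j,\om'j],\\
J(\om_1,\om_2,\om_3)=-(\om_3aj,\om_2aj,\om_1aj).
\end{gather*}
We have $J\cc=-\cc$. Also $-JW_1$ is non-negative and supported on $\eps_0$-hexagons, and
\[
\partial(W_1-JW_1)=2\cc+e_1-Je_1 .
\]
We will find a 2-chain $V$, supported on $\eps_2$-hexagons with regular entries, such that $\partial V=e_1-Je_1$ and $|V|\le C\eta/N^2$. For small $\eta$, condition (2) then shows that $W=(W_1-JW_1-V)/2$ is a filling.

\emph{Step 3. Construction of $V$.}
Fix an edge $E$ of $e_1$, running from $\om$ to $\om'$. The measures used below are the $\mu_g$, the point masses at $\om$ and $\om'$, and their translates by words in $A$ of length at most 3. A measure is \emph{near} $g$ if it is supported within an absolute constant times $\eps_3$ of $g$. Write $X\sim X'$ if $X-X'$ is the boundary of a combination of boundedly many faces whose entries are near some $g,gab,gabab$, with coefficients from a fixed finite set of rationals. All frames $g$ will lie within a distance of $x(\om)$ that is bounded in terms of $\eps_3$. By the choice of $\eps_3$ and $\ell$, these faces are averages of $\eps_2$-hexagons with regular entries.

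For $\mu,\mu'$ near $g$ and $\nu$ near $gb$, put
\[
s_\nu(\mu,\mu')=[\mu,\nu]-[\mu',\nu].
\]
Its boundary is $\mu'-\mu$. With $\xi=\mu_{gab}$ we have
\[
\partial\bigl((\mu,\xi,\nu a^{-1})-(\mu',\xi,\nu a^{-1})\bigr)
=\seg\mu-\seg{\mu'}+s_\xi(\mu a,\mu'a)-s_\nu(\mu,\mu').
\]
Only the last term involves $\nu$. So, up to $\sim$, $s_\nu(\mu,\mu')$ does not depend on $\nu$, and we write it as $s(\mu,\mu')$. For $\mu,\mu',\mu''$ near $g$ and $\nu,\nu'$ near $gb$, we get
\begin{align}
\seg\mu+s(\mu a,\mu'a)&\sim s(\mu,\mu')+\seg{\mu'},\label{eq:r1}\\
[\mu,\nu]+s(\nu,\nu')&\sim s(\mu,\mu')+[\mu',\nu'],\label{eq:r2}\\
s(\mu,\mu')+s(\mu',\mu'')&\sim s(\mu,\mu'').\label{eq:r3}
\end{align}
The first is the boundary formula above. The second is the identity $[\mu,\nu]-[\mu',\nu']=s_\nu(\mu,\mu')-s_{\mu'}(\nu,\nu')$. The third is an identity for a fixed $\nu$.

Now suppose $\mu$ and $\mu'$ are near frames that are a bounded distance apart. Join these frames by a path of bounded length, subdivided at $g_0,\dots,g_q$ into steps of length at most $\eps_3$. Let $p(\mu,\mu')$ be the sum of $s$ along the sequence $\mu,\mu_{g_0},\dots,\mu_{g_q},\mu'$. As $\pi_1(G)=\mathbb Z/2$, a loop traversed twice bounds a disk. By compactness, for loops of bounded length this disk can be cut into boundedly many triangles of diameter at most $2\eps_3$. Applying \eqref{eq:r3} and dividing by 2, the sum of $s$ around such a loop is $\sim0$. So, up to $\sim$, $p$ is independent of the path and is additive.

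Consider
\[
X(\mu)=\seg\mu-p(\mu,\mu a),\qquad Y(\mu,\nu)=[\mu,\nu]-p(\mu,\nu),
\]
with $\mu$ near $g$ and $\nu$ near $gb$. By \eqref{eq:r1} and \eqref{eq:r2}, their classes do not change when $g$ moves along a path of bounded length. Moving $g$ to $gb$ gives $Y(\mu,\nu)\sim Y(\nu,\mu)\sim-Y(\mu,\nu)$, so $Y\sim0$. In the boundary of the face $(\mu_g,\mu_{gab},\mu_{gabab})$ the terms $p$ form a loop. Thus $3X+3Y\sim0$, and $X\sim0$.

It follows that $E\sim p(\om,\om')$ and $JE\sim p(\om j,\om'j)$. For each vertex $\om$ of $e_1$, fix one representative $\gamma(\om)$ of $p(\om,\om j)$, independently of $E$. Then
\[
E-JE\sim\gamma(\om)-\gamma(\om').
\]
Multiply by the coefficient of $E$ in $e_1$ and sum over $E$. The right sides cancel because $e_1$ is a cycle. The faces that were used add up to a chain $V$ with $\partial V=e_1-Je_1$.

\emph{Step 4. The size of $V$.}
A face used in step 3 has at most two entries coming from the point masses. It has two only in \eqref{eq:r2}, when $E$ is a seam, and then one comes from each end of $E$. The other entries have atoms at most $C/N$. By (1) and \eqref{eq:e1}, the terms with two, one and no point masses contribute to a given coefficient of $V$ at most
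\[
\frac{C\eta}{N}\cdot\frac CN,\qquad C\eta\cdot\frac C{N^2},\qquad C\eta N\cdot\frac C{N^3},
\]
respectively. So $|V|\le C\eta/N^2$. Finally, each $\mu_g$ is uniform on at most $N/c$ elements, and each term involves a bounded number of these measures. This bounds the denominators.
\end{proof}

\section{Construction of the cuffs and weights}\label{sec:construction}

The aim of this section is the following result.

\begin{theorem}\label{thm:filling}
There are constants $\delta$, $D$ and $C_0$ such that every $M$ has a $\delta$-system $\Omega$ and a filling $W$ with $DW$ integral. Each unit ball of $G$ contains at most $C_0$ elements of $\Omega$, and each frame based in the thick part is within $\eps_0$ of an element of $\Omega$.
\end{theorem}

Away from the thin part, $\Omega$ will be evenly spread with density $N$, and the weights will be $w/N^2$. This cannot be continued far into the thin part with $N$ bounded. There we copy the cuffs from those pieces of bent planes that come back out within a bounded distance. Lemma \ref{lem:correct} cannot correct errors at the deepest levels, so the equations have to be solved exactly there.

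\subsection{Choice of constants}

Choose $\eps<\eps_1/2$ so small that, in an $\eps$-system, a triple with two $2\eps$-seams is an $\eps_1$-hexagon. Take $\PP$, $w$ and $v$ from lemma \ref{lem:bent}. Choose $\eps_2,c>0$ so that $w\ge2c$ on the $\eps_2$-hexagons of any $\eps_2$-system, and so that a ball of radius 2 has measure at most $1/c$. Take $\ell,\rho,\eta$ from lemma \ref{lem:correct}. Put $u=10\ell$, and fix a positive rational $\theta<\min\{\eta,1\}/10$.

Five more constants are then chosen, each in terms of the earlier ones:
\[
\delta\text{ small},\quad L\text{ large},\quad \delta'\text{ small},\quad n\text{ large},\quad N\text{ large and even}.
\]
We write $o(1)$ for a quantity that these choices make as small as we wish, uniformly in $M$. In this section $C$ may depend on all the constants except $N$.

\subsection{Tubes and horoballs}

The components of the thin part lift to disjoint horoballs and tubes about geodesics. Let $\mathcal B$ consist of the horoballs and the tubes of radius at least $R=n+L$. The \textbf{depth} $t$ of a point of $B\in\mathcal B$ is its distance from $\partial B$, and all other points have depth zero. A frame has the depth of its base point. The function $t$ is 1-Lipschitz, and is concave on each $B$.

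Along a unit speed geodesic in $B$, at points where $t\le R-1$, we have
\[
t''\le-\tfrac34\bigl(1-(t')^2\bigr).
\]
This is because the level surfaces there have principal curvatures at least $\tanh1>3/4$. Integration gives the first two of the following facts.
\begin{enumerate}
\item[(T1)] A geodesic segment in $B$ on which $t\le\tau\le R-1$ has length at most $4\tau+2$.
\item[(T2)] If $t'\le4/5$ at a point where $t\le R-2$, then $t$ increases by less than 1 from there on in $B$.
\item[(T3)] Seen from a point of $B$ of depth at most $8u$, the set $B\cap\{t\ge\tau\}$ has visual diameter tending uniformly to zero as $\tau\to\infty$.
\end{enumerate}
The third holds because this set is convex and at distance at least $\tau-8u$.

The \textbf{line} of a frame $g$ is the geodesic through the points $ga^io$. A frame in $B$ is \textbf{steep} if its line reaches depth $L-1$ in $B$. By (T3), at each point of depth at most $8u$ the steep frames are a proportion $o(1)$ of all frames. Also an $\eps_1$-hexagon in $B$ at such a depth has at most one steep entry, since the six ends of its three lines are a definite visual distance apart.

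For a bent plane $F$ and $B\in\mathcal B$, let $\Pi=\{\lambda:F(\lambda)o\in B\}$. Call $(F,B)$ a \textbf{patch} if $\Pi$ is non-empty and has diameter at most $n$ in the word metric. The frames of a patch have depth at most $2n+2$.

\begin{lemma}\label{lem:tight}
Let $y\in B$ have depth at most $8u$. Given that $F(1)o=y$, the probability that $(F,B)$ is not a patch is at most $\sigma$, where $\sigma=\sigma(n)\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
If $(F,B)$ is not a patch, then $F(\lambda)o\in B$ for some $\lambda$ of length greater than $n/2$. By lemma \ref{lem:qi} and (T1), the segment from $y$ to $F(\lambda)o$ reaches a depth that tends to infinity with $n$. By (T3), its direction lies in a set which depends only on $y$, $B$ and $n$, and has diameter at most $\beta_n$, where $\beta_n$ decreases to zero.

The frame $F(1)$ is uniformly distributed at $y$ and is independent of $F(1)^{-1}F$. So the probability is at most the expected visual measure of the $\beta_n$-neighbourhood of the directions from $o$ to the points $F(1)^{-1}F(\lambda)o$ with $|\lambda|>n/2$. These neighbourhoods decrease to a quasicircle, which has measure zero. The lemma follows by dominated convergence.
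\end{proof}

\subsection{Cells, strings and types}

Let $O=\{t\le u\}$. Every point of depth at most $2n+8u$ is within a bounded distance of the thick part. So it has boundedly many $\Gamma$-translates within distance 1. Considering powers of an element of $\Gamma$, we see that its injectivity radius is bounded below.

Partition $O$ and $\{u<t\le2n+8u\}$ separately into the Voronoi sets $Q$ of fine $\Gamma$-invariant maximal separated subsets. We can arrange that the sets $Q$ have trivial stabilisers and that at most $C$ of them meet any unit ball. Those in $O$ have volume at least $1/C$, since the complement of $O$ is a union of convex sets that are far apart. Identify the frames over $Q$ with $Q\times K$ by radial parallel transport. Partition $K$ into finitely many sets $K_i$ of positive measure, which are permuted by right multiplication by $r$ and depend only on $\delta$. The sets $Q\times K_i$ are the \textbf{cells}. We make their diameters less than $\delta/10$.

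Let $g$ be a frame over $O$, and let $p\ge1$ be least such that $ga^p$ is over $O$, if there is such a $p$. The \textbf{string} of $g$ consists of the $4p$ frames
\[
ga^i,\quad ga^ir,\quad ga^{i+1}j,\quad ga^{i+1}jr\qquad(0\le i<p).
\]
Four of these lie over $O$. They are the \textbf{initial} frames, and they all have the same string. A string is \textbf{short} if $p=1$ and \textbf{long} otherwise. A long string lies in one $B$. By concavity of $t$, a coset $gA$ contains at most one long string in each $B$.

The initial frames of long strings lie in $I=\{g:t(g)\le u<t(ga)\}$. Let $I'\subset I$ be the set where $t(ga)-t(g)>1$. By (T2), a string that goes deeper than $u+3$ has its initial frames in $I'$. Choose a $\Gamma$-invariant maximal $\delta'$-separated subset of $I'$. Assign each frame of $I$ within $\delta'$ of this subset to a nearest member, equivariantly. The resulting sets are the \textbf{types}.

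The set $I$ is bounded by the hypersurfaces $t(g)=u$ and $t(ga)=u$. These have bounded geometry, and at most one of them passes close to a given point of $I'$. So the measure of a type has a positive lower bound that depends on $\delta'$ but not on $n$ or $N$.

A type is \textbf{high} if the line of one of its frames reaches depth $L$ in $B$, and \textbf{low} otherwise. By (T1), we can choose $\delta'$ so that the following hold. All frames of a high type are steep. If $g,g'$ have the same low type and $g\alpha$ is in the string of $g$, where $\alpha\in A$, then $d(g\alpha,g'\alpha)<\delta$.

\subsection{The cuff system}

In each long string in $B$ of a patch $(F,B)$, \textbf{mark} one of the four initial frames, uniformly and independently at random. The string is given the type of its marked frame, if there is one.

Give the marked patches the measure obtained by restricting $\PP$ to the event $1\in\Pi$, for each $B$, and dividing by $|\Pi|$. Put two marked patches in the same class if, after a translation in $\Lambda$, they have the same $B$, the same $\Pi$, the same cell for each $F(\lambda)$ with $\lambda\in\Pi$, and the same marked corners and types. Give the short strings the measure $m/4$ on their frames, and put two in the same class if they meet the same four cells. The group $\Gamma$ acts freely on the classes, and at most $C$ classes have frames in a given unit ball.

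From each class, of measure $z$ say, choose $\lfloor Nz/2\rfloor$ members, equivariantly. Take two copies of everything chosen. Let $\Omega$ be the disjoint union of the chosen short strings and the long strings in $B$ of the chosen patches $(F,B)$. Let $x$ be the obvious map. An element of $\Omega$ is \textbf{high} if its string has a high type, and \textbf{low} otherwise.

Let $\mathcal E$ be a condition on a marked patch and a corner $\lambda\in\Pi$. Suppose it depends only on the data defining the classes, and confines $F(\lambda)$ to a unit ball. Let $\PP(\mathcal E)$ be the $\PP$-measure of the marked patches that satisfy it with $\lambda=1$. By invariance under $\Lambda$, this is the integral, over marked patches, of the number of corners satisfying $\mathcal E$. Hence
\begin{equation}\label{eq:count}
N\PP(\mathcal E)-C\le\#\{\text{corners of chosen patches satisfying }\mathcal E\}\le N\PP(\mathcal E).
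\end{equation}
Adding the short strings, each cell $U=Q\times K_i$ contains at most $Nm(U)$ elements. This gives condition (1) of lemma \ref{lem:correct}. If $Q\subset\{t\le8u\}$, then lemma \ref{lem:tight} gives
\begin{equation}\label{eq:cell}
Nm(U)-N\sigma\, m(Q\times K)-C\le\#x^{-1}(U)\le Nm(U).
\end{equation}
In particular every cell over $O$ is occupied. As high elements are steep, \eqref{eq:count} also shows that
\begin{equation}\label{eq:rare}
\text{a unit ball of depth at most $8u-1$ contains $o(1)N$ high elements.}
\end{equation}

\begin{lemma}
$\Omega$ can be made into a $\delta$-system in such a way that $r$ and $aj$ act within strings by right multiplication, as does $j$ on the elements that are not initial.
\end{lemma}

\begin{proof}
We only have to define an involution $j$ on the initial elements, commuting with $r$ and $\Gamma$, with $d(x(\om j),x(\om)j)\le\delta$. These elements are exactly the ones over $O$. Fix one $Q\subset O$ in each $\Gamma$-orbit. Let $\Omega_Q$ be the set of elements over $Q$ in the first of the two copies, taken modulo $r$. We want a bijection $\phi$ of $\Omega_Q$ that sends each $\om$ to within $\delta$ of $x(\om)j$, modulo $r$.

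Given a non-empty subset of $\Omega_Q$, let $X\subset K/\langle r\rangle$ be the union of the images of the $K_i$ that it occupies. Let $X'$ be the union of the images of the $K_i$ that come within $\delta/10$ of $Xj$. Every element in $Q\times X'$ is a possible partner for some member of the subset. If $X'$ is everything, Hall's condition holds for this subset. Otherwise $X'$ has larger measure than $X$, because $K/\langle r\rangle$ is connected. There are finitely many possible $X$, so the ratio exceeds 1 by an amount depending only on $\delta$. By \eqref{eq:cell} and the lower bound on the volume of $Q$, Hall's condition holds when $n$ and $N$ are large.

So $\phi$ exists. Lift it to a bijection that commutes with $r$ and satisfies $d(x(\phi\om),x(\om)j)\le\delta$. Let $j$ exchange $\om$ in the first copy with $\phi\om$ in the second.
\end{proof}

\subsection{Two families of weights}

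Let $S(\om_1,\om_2,\om_3)$ be $w(x(\om_1),x(\om_2),x(\om_3))/N^2$, rounded down to a multiple of $N^{-3}$. By \eqref{eq:cell}, sums of $S$ are Riemann sums. So \eqref{eq:v} gives, for $\om$ of depth at most $7u$,
\begin{equation}\label{eq:S}
\sum_{\om''}S(\om a^{-1},\om',\om'')=\frac{v(x(\om),x(\om'))+o(1)}N,\qquad
\sum_{\om',\om''}S(\om,\om',\om'')=1+o(1).
\end{equation}
The function $v$ is symmetric, and the number of relevant $\om'$ is at most a fixed multiple of $N$. Therefore
\begin{equation}\label{eq:dS}
\partial S-\cc\text{ has mass $o(1)$ at each vertex of depth at most $7u-10$.}
\end{equation}

The second family comes from the patches. Consider a cuff of a chosen patch whose string has a type, and let $\lambda_0$ be its marked corner. If the type is high, let $s\in\Omega$ be the marked element of this same string. If the type is low, let $s$ be a uniformly random marked element of that type, chosen independently for different cuffs. Send $\lambda_0\alpha$ to $s\alpha$ for each $\alpha\in A$. If $F(\lambda_0\alpha)$ has depth more than $2u$ in $B$, then $s\alpha$ lies in the string of $s$ and is within $\delta$ of $F(\lambda_0\alpha)$.

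Each cyclic triple $(\lambda,\lambda ab,\lambda abab)$ whose frames all have depth more than $2u$ in $B$ is thus sent to a random $2\eps$-hexagon. Let $P$ be the sum of the expected values, over all such triples in all chosen patches.

\begin{lemma}\label{lem:P}
The chain $P$ has the following properties.
\begin{enumerate}
\item $\partial P-\cc$ has mass zero at each vertex of depth more than $2u+10$.
\item $P=S+o(1)/N^2$ on faces with low entries of depth between $2u+10$ and $7u+10$.
\item If $\om$ is low and has depth in this range, the faces that contain both $\om$ and a high element have total $P$-weight $o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element $\om$ of depth more than $2u+10$ can be written uniquely as $s\alpha$, where $s$ is the marked element of its string and $x(\om)=x(s)\alpha$. Let $T$ be the type of $s$, and $n_T$ the number of marked elements of type $T$.

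(1) The seams at $\om$ cancel within each patch, for every outcome of the random choices. If $T$ is high, then $\seg\om$ is used exactly once. If $T$ is low, it is used with probability $1/n_T$ by each of exactly $n_T$ cuffs.

(2) Write $\om_i=s_i\alpha_i$, with types $T_i$. Then $n_{T_1}n_{T_2}n_{T_3}P(\om_1,\om_2,\om_3)$ counts the corners $\lambda$ of chosen patches such that $\lambda(ab)^{i-1}\alpha_i^{-1}$ is marked and has type $T_i$, for $i=1,2,3$. By \eqref{eq:count} and lemma \ref{lem:tight}, this count and $n_{T_i}$ are respectively
\[
\frac N{4^3}\int_{T_1\alpha_1\times T_2\alpha_2\times T_3\alpha_3}w
\qquad\text{and}\qquad \frac N4\,m(T_i),
\]
up to errors of at most $C$ plus a fixed multiple of $\sigma N$. The lower bound on $m(T_i)$ does not depend on $n$ or $N$, so these errors are negligible. Thus $N^2P$ is, up to $o(1)$, the average of $w$ over $\prod T_i\alpha_i$. Each $T_i\alpha_i$ lies within $\delta$ of $x(\om_i)$, and (2) follows.

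(3) The weight in question is $1/n_T$ times the number of corners $\lambda$ such that $\lambda\alpha^{-1}$ is marked of type $T$, and $\lambda ab$ or $\lambda abab$ is on a high string. By \eqref{eq:count}, this number is at most $N/4$ times the integral of $w(g_1,g_2,g_3)$ over the set where $g_1\in T\alpha$ and $g_2$ or $g_3$ is steep. The function $w$ is bounded and steep frames are a proportion $o(1)$, so this integral is $o(1)m(T)$.
\end{proof}

\subsection{Joining the two families}

Along a high string, $P$ comes from a single patch and need not be close to $S$. So we need an exact transition from $P$ to $S$ along each high string. Call a high element \textbf{deep} if its depth is more than $5u$, and a \textbf{bridge} element if its depth is in $(4u,5u]$. An $\eps_1$-hexagon with a bridge entry has no other high entry. Define $W_0$ to be zero except on $\eps_1$-hexagons, and on those with no bridge entry put
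\[
W_0=\begin{cases}
P&\text{if some entry is deep,}\\
P&\text{if all entries are low and one has depth more than }3u,\\
S&\text{otherwise.}
\end{cases}
\]

The bridge elements fall into maximal runs $\om_1,\dots,\om_q$, where $\om_i=\om_0a^i$. By concavity of $t$, exactly one of $\om_0$ and $\om_{q+1}$ is deep. Call the member of the run next to it the \textbf{last} one. The boundary of a face $(\om_i,y,z)$ contains $[za,\om_i]$ and $[\om_{i+1},y]$. Regard the weights on the faces containing $\om_i$ as a measure $\pi_i$ on the pairs $(za,y)$, with marginals $\pi_i^-$ and $\pi_i^+$. The equation $\partial W_0=\cc$ holds on all edges at $\om_i$ exactly when $\pi_{i-1}^+$ and $\pi_i^-$ are the same probability measure.

Let $S_i$ be the measure that $S$ gives in this way. Define probability measures $p_1,\dots,p_{q+1}$ as follows. If $\om_0$ is deep, put $p_1=\pi_0^+$. If $\om_{q+1}$ is deep, put $p_{q+1}=\pi_{q+1}^-$. These come from $P$, and have mass 1 by lemma \ref{lem:P}. For every other $i$, let $p_i$ be the pointwise maximum of $S_{i-1}^+$ and $S_i^-$, divided by its total mass. By \eqref{eq:S} that mass is $1+o(1)$, so $p_i$ dominates both $(1-\theta)S_{i-1}^+$ and $(1-\theta)S_i^-$.

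For $1\le i\le q$, let $\chi_i=0$ if $\om_i$ is last, and $\chi_i=(1-\theta)S_i$ otherwise. Its total mass $|\chi_i|$ is less than 1. Put
\[
\pi_i=\chi_i+\frac{(p_i-\chi_i^-)\otimes(p_{i+1}-\chi_i^+)}{1-|\chi_i|}.
\]
This measure is non-negative, and its marginals are $p_i$ and $p_{i+1}$. Each face in its support has two $2\eps$-seams, so it is an $\eps_1$-hexagon. This completes the definition of $W_0$.

\begin{proof}[Proof of theorem \ref{thm:filling}]
We check the remaining conditions of lemma \ref{lem:correct}. Let the regular elements be the low ones of depth at most $7u$ and the high ones of depth at most $5u-2$. No regular element is deep or last. So on an $\eps_2$-hexagon with regular entries, $W_0$ is at least $(1-\theta)(2c-o(1))/N^2$, by its definition and lemma \ref{lem:P}(2). This is condition (2).

The coefficients of $e=\partial W_0-\cc$ at a vertex $\om$ depend only on the faces containing $\om$ or $\om a^{-1}$. By lemma \ref{lem:P}(1) and the choice of the $\pi_i$, they vanish if $\om$ is high of depth more than $4u+2$, or low of depth more than $6u$. At the other vertices we compare $W_0$ with $S$.

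If $\om$ is high of depth at most $4u+4$, then the sum of $|W_0-S|$ over the faces containing $\om$ is at most $2\theta+o(1)$. Now let $\om$ be low of depth at most $6u+2$. We claim that the corresponding sum is $o(1)$. For faces with only low entries this follows from lemma \ref{lem:P}(2). Any other face on which $W_0\ne S$ has a deep or bridge entry. These faces have total $S$-weight $o(1)$, by \eqref{eq:rare}. Those with a deep entry have total $W_0$-weight $o(1)$, by lemma \ref{lem:P}(3).

Those with a bridge entry have total $W_0$-weight at most the sum of $p_i(\om)+p_i(\om a)$ over all runs and all $i$. The measures $p_i$ made from $S$ have atoms at most a fixed multiple of $1/N$, and by \eqref{eq:rare} only $o(1)N$ of them are nearby. The measures $p_i$ made from $P$ contribute $o(1)$ in total, by lemma \ref{lem:P}(3) applied to $\om a^{-1}$, $\om$ and $\om a$. This proves the claim. By \eqref{eq:dS}, $e$ has mass at most $4\theta+o(1)<\eta$ at every vertex. This is condition (3).

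Each generator of $A$ changes depth by less than 2, and an element can only pass to a different string over $O$. So all elements of depth at most $4u+2$ are safe, as are all low elements of depth at most $6u+2\ell$. In particular every vertex where $e$ has positive mass is safe. A ball $U$ as in condition (4) contains $(1-o(1))Nm(U)$ elements, by \eqref{eq:cell}. Those that are not safe are high, and so number $o(1)N$. This gives condition (4).

The coefficients of $W_0$ are obtained by boundedly many arithmetic operations from $\theta$, bounded multiples of $N^{-3}$ and the bounded integers $n_T$. So they have a common denominator independent of $M$. Lemma \ref{lem:correct} now gives $W$ and $D$, and we take $C_0=N/c$. The last statement of the theorem holds because every cell over $O$ is occupied.
\end{proof}

\section{The $k$-plane property}\label{sec:planes}

\subsection{Hyperbolic manifolds}

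The next lemma is standard. It turns a bound on the number of planes through a ball into the $k$-plane property.

\begin{lemma}\label{lem:helly}
There is $r_0$ such that, for any finite family of pairwise intersecting closed convex sets in $\HH^3$, some ball of radius $r_0$ meets all of them.
\end{lemma}

\begin{proof}
Call the sets $H_i$, and let $y_i$ be the point of $H_i$ nearest to $o$. Number them so that $y_1$ is farthest from $o$. For any $z\in H_i$, the segment $[o,z]$ passes within a universal distance of $y_i$, as the triangle $o,y_i,z$ is degenerate or has an angle of at least $\pi/2$ at $y_i$. Take $z\in H_1\cap H_i$. Then $[o,z]$ passes near $y_i$ and $y_1$, in that order up to a bounded error. So $y_1$ is within a universal distance of $[y_i,z]\subset H_i$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:hyp}]
Apply lemma \ref{lem:glue} to the filling in theorem \ref{thm:filling}. Identify the universal cover of a component of $\hat\Sigma$ with the tiled plane. The labels of its corners, followed by $x$, give a map $F:\Lambda\to G$ as in lemma \ref{lem:qi}. Let $\Sigma'$ be the component of $\Sigma$ below it. The map $F$ is equivariant for the monodromy $\pi_1(\Sigma')\to\Gamma$. As $\lambda\mapsto F(\lambda)o$ is a quasi-isometric embedding, the monodromy is injective and its image is quasi-Fuchsian.

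Let $H$ be the closed 1-neighbourhood of the convex hull of the limit set. Each component of $\partial H$ is an embedded plane that separates the two components of the domain of discontinuity. Choose one of the two, $\Gamma$-equivariantly. It projects to a $\pi_1$-injective immersion of $\Sigma'$ in $M$. These immersions form our collection.

By stability of quasi-geodesics, $H$ lies within a distance of $F(\Lambda)o$ that depends only on $\kappa$. Suppose that finitely many distinct planes intersect in pairs. By lemma \ref{lem:helly}, there is a ball of bounded radius in $G$ such that each of the corresponding components of $\hat\Sigma$ has a corner labelled in this ball. The ball contains boundedly many elements of $\Omega$, and each labels $32D\cdot D!$ corners. So the number of planes is bounded.

Finally, suppose a geodesic passes through a point of the thick part. Choose a frame $g$ at this point so that the geodesic is normal to $g\HH^2$. Some element of $\Omega$ is within $\eps_0$ of $g$, and it labels a corner. By lemma \ref{lem:qi}, the corresponding plane separates the ends of the geodesic.
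\end{proof}

\subsection{Aspherical manifolds}\label{sec:seifert}

\begin{proof}[Proof of theorem \ref{thm:main}]
By geometrisation, a closed orientable aspherical 3-manifold $M$ is Haken, or hyperbolic, or Seifert fibered over a Euclidean or hyperbolic orbifold $S^2(p_1,p_2,p_3)$; see \cite{AFW,Sc}. An embedded two-sided incompressible surface has the 2-plane property. In the hyperbolic case take any one of the surfaces in theorem \ref{thm:hyp}.

In the Seifert fibered case, $\pi_1(M)$ maps onto a triangle group $\Delta$ acting on $\mathbb E^2$ or $\HH^2$. The universal cover of $M$ is fibered by lines over this plane. The preimage of the axis $l$ of a translation in $\Delta$ is a plane that covers an immersed $\pi_1$-injective torus. So it is enough to choose $l$ such that the number of pairwise intersecting translates is bounded. In the Euclidean case the translates have at most three directions, which gives the 4-plane property.

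In the hyperbolic case the angles $\pi/p_i$ lie in $[0,\pi/2]$ and have sum at most $41\pi/42$. The triangles with such angles and with incentre $o$ form a compact family, if ideal vertices are allowed. So their inradii are bounded below. Thus $o$ has trivial stabiliser and a uniformly separated orbit under $\Delta$. The three sides of a triangle do not lie in a pencil, so the product of the reflections in them is a glide reflection. Let $l$ be its axis, and let $\gamma\in\Delta$ be its square. By compactness, the translation length of $\gamma$ and the distance from $o$ to $l$ are bounded. So every point of $l$ is within a bounded distance of $\langle\gamma\rangle o$. Hence any translate of $l$ that meets a ball of radius $r_0$ is $gl$, for some $g\in\Delta$ with $go$ at a bounded distance from that ball. There are boundedly many such $g$, and lemma \ref{lem:helly} completes the proof.
\end{proof}

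\subsection{Cube complexes}

\begin{proof}[Proof of corollary \ref{cor:cube}]
If $\pi_1(M)$ is infinite and $M$ is not aspherical, then $\pi_1(M)$ is $\mathbb Z$ or a non-trivial free product. In this case, and also if $M$ is Haken, it acts on a tree without a fixed point.

For hyperbolic and Seifert fibered manifolds, use the planes constructed above. By \cite{Sa1}, $\pi_1(M)$ acts on a CAT(0) cube complex whose hyperplanes correspond to these planes, and in which a $d$-cube gives $d$ pairwise crossing planes. So the dimension is less than $k$. Suppose the ends of the axis of an element $\gamma$ are separated by one of the planes. In the Seifert fibered case we mean that the axis of its image in $\Delta$ crosses $l$ transversely, and there are such elements. Then a power of $\gamma$ moves a half-space properly into itself. So $\gamma$ has unbounded orbits on the cube complex and fixes no point.

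Now let $M$ be hyperbolic. The action is cocompact, since there are finitely many orbits of planes and their stabilisers are quasiconvex \cite{Sa2,BW}. By theorem \ref{thm:hyp}, a non-trivial element with a fixed point has its axis in the thin part. This axis is therefore the core of a tube. The cores form a locally finite family, while a non-elementary subgroup of $\Gamma$ has infinitely many axes meeting some compact set. So each non-trivial point stabiliser is elementary, and lies in the cyclic stabiliser of one core.
\end{proof}

\begin{remark}
The proof uses compactness at several points, and we have not computed $k$. It does not decide whether $k=4$ is enough for closed hyperbolic 3-manifolds, or which of them meet the disk-condition itself.
\end{remark}

\end{document}
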